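\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[The Ernst equation near the focusing singularity]{The hyperbolic Ernst equation\\ near the focusing singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two colliding plane gravitational waves focus each other at the diagonal edge of the triangle in which the hyperbolic Ernst equation is posed. We determine the behavior at this edge for all smooth incoming waves, with no assumption of smallness, polarization, or genericity. Every solution is approximated there, uniformly and at a power rate, by members of one explicit family of solutions, given by quotients of determinants built from a Hankel matrix. The family begins with the solutions of Kasner, Taub, and Lim, and the parameters are obtained from the incoming waves through a linear Riemann--Hilbert problem. The approximation remains valid through spikes of every order and at accumulation points of spikes. We also parametrize the incoming waves by curves on a two-sphere and characterize exactly the collisions whose spacetime has a $C^2$ extension. Finally, we show that every wave can be met by a second wave which turns any given compact part of the edge into a smooth horizon.
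\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1971, Khan and Penrose \cite{KP} found that two impulsive plane gravitational waves which meet head-on focus each other into a curvature singularity. Fifteen years later, Chandrasekhar and Xanthopoulos \cite{CX} exhibited a collision which ends in a smooth horizon instead. To say what a given pair of waves will produce has been a central aim of the subject ever since, see \cite{G}.

Behind the two wave fronts, Einstein's vacuum equations reduce to the hyperbolic Ernst equation
\begin{equation}\label{ernst}
(\re\E)\Big(\E_{xy}-\frac{\E_x+\E_y}{2(1-x-y)}\Big)=\E_x\E_y
\end{equation}
in the triangle $D=\{x\ge0,\ y\ge0,\ x+y<1\}$. The incoming waves supply the values
\begin{equation}\label{data}
\E(x,0)=\E_0(x),\qquad \E(0,y)=\E_1(y).
\end{equation}
Lenells and Mauersberger \cite{LM} represented the solution of this Goursat problem by means of a Riemann--Hilbert (RH) problem, and found its behavior at the two edges which carry the data. The waves focus at the third edge, $x+y=1$, where that RH problem degenerates. This edge is the subject of the present paper. There are four results, all valid for arbitrary smooth data:

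\begin{itemize}
\item Theorem \ref{th1} is a connection formula. At each point of the edge, the solution approaches a Kasner solution $(1-x-y)^v$, up to an isometry of the target. Both the velocity $v$ and the isometry are read off from a limiting RH problem. This prepares the ground for the other results.

\item Theorem \ref{th2}, the main result, gives the \emph{uniform} asymptotics. The convergence in Theorem \ref{th1} is in general not uniform, because $v$ jumps at the so-called spikes. We show that a single explicit family of exact solutions accounts for all of the nonuniformity, in every solution. We also show that spikes cannot accumulate where the data are analytic.

\item Theorem \ref{th3} solves the inverse problem. The spectral data of a wave form a curve on a two-sphere. Once the front of the wave is fixed, every smooth curve comes from exactly one wave.

\item Theorem \ref{th4} classifies the horizons. The spacetime has a $C^2$ extension across the edge if and only if the curves of the two waves are antipodal on some interval and $v=1$ at one point of it. Such a partner can be found for any given wave.
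\end{itemize}

For collinear polarization, \eqref{ernst} is equivalent to a linear equation, and the behavior at the diagonal was found by Yurtsever \cite{Y1} and, to all orders, by Mauersberger \cite{M}. No spikes in $v$ occur in that case. For general polarization, Yurtsever \cite{Y2} gave a formal analysis and argued that horizons are unstable.

The closest rigorous work concerns Gowdy spacetimes, which obey the same equation. Ringstr\"om \cite{R1,R2} proved that the asymptotic velocity exists at every point, that the curvature blows up where $v\neq1$, and that smooth expansions hold near points with $0<v<1$. He also proved that a generic solution has finitely many spikes, all nondegenerate, and deduced strong cosmic censorship. In particular, the existence of a velocity and the curvature statement in Theorem \ref{th1} are due to him. Spikes were first seen numerically \cite{BM}. Rendall and Weaver \cite{RW} constructed them with the Gowdy-to-Ernst transformation, which Ringstr\"om uses in reverse to lower the velocity. Lim \cite{L} found an explicit spike solution, and simulations indicate that it models spikes in general solutions \cite{LAGP}. Li \cite{Li} described the bounces rigorously for an open class of data. Horizons in Gowdy spacetimes are studied in \cite{CIM,CL}, and conserved quantities which stay regular at the singularity in \cite{NS}. We know of no earlier asymptotic formula which holds uniformly for all solutions, and of no exact criterion for a horizon in terms of noncollinear incoming waves.

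Spectral data closely related to ours appear in the work of Hauser and Ernst \cite{HE1} and of Alekseev and Griffiths \cite{AG}. Theorem \ref{th3} is a relative of the generalized Geroch conjecture proved in \cite{HE2}, and its proof uses the factorization method of \cite{BrM}.

Our approach rests on two observations:
\begin{enumerate}[$(i)$]
\item The eigenfunction of the Lax pair is unitary on its branch cut. Hence the metric is the value of an extremal problem of Szeg\H{o} type, as in prediction theory \cite{WM}. Such a value is stable under relative errors in the weight, however degenerate the problem may be. We therefore never have to invert an RH problem which is about to become unsolvable, which is what happens near a spike.
\item When the cut shrinks to a point, the weight becomes a pure power, and the rest of the data enter through one polynomial at infinity. The extremal problem is then finite-dimensional and can be solved in closed form. The triangular matrices which arise are those of the Atiyah--Ward ansatz \cite{AW}.
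\end{enumerate}

We treat the leading order of the asymptotics, and we do not consider the two endpoints of the edge. For collisions of waves which are not plane, see \cite{JL}.

\subsection{Organization of the paper}
Section \ref{notationsec} fixes notation and Section \ref{mainsec} states the theorems. The Lax pair is studied in Section \ref{laxsec}, and the explicit family in Section \ref{spikesec}. Section \ref{proofsec} contains the proofs of the theorems. Examples are worked out in Section \ref{examplesec}.

\section{Notation}\label{notationsec}

\subsection{Waves and solutions}
A \emph{wave} is a function $\E_0\in C([0,1))\cap C^\infty((0,1))$ such that $\E_0(0)=1$, $\re\E_0>0$, and $x^\alpha\E_{0x}\in C([0,1))$ for some $\alpha\in[0,1)$. The singular fronts of gravitational waves, for which $\alpha=1/2$, are included. For any two waves, the problem \eqref{ernst}--\eqref{data} has a unique solution in the sense of \cite[Definition 3.1]{LM}, and it is smooth in $\Int D$ (Lemma \ref{existlemma}).

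We identify $\E$ with the positive definite unimodular matrix
\begin{equation}\label{gdef}
g=\Lambda^T\Lambda=\frac1{\re\E}\begin{pmatrix}|\E|^2&\im\E\\ \im\E&1\end{pmatrix},\qquad
\Lambda=\frac1{\sqrt{\re\E}}\begin{pmatrix}\re\E&0\\ \im\E&1\end{pmatrix}.
\end{equation}
The hyperbolic distance $\dist(g,g')$ is the logarithm of the largest eigenvalue of $g^{-1}g'$. If $M$ is real with $\det M=\pm1$, then $g\mapsto M^TgM$ is an isometry and takes solutions to solutions. We write
\[
\rho=1-x-y,\qquad r=\rho/4,\qquad s=(x+1-y)/2 .
\]
The spacetime $\mathcal M$ is $\Int D\times\R^2$ with the metric
\begin{equation}\label{metric}
-2\Omega\,dx\,dy+\rho\,g_{ab}\,d\xi^ad\xi^b,
\end{equation}
where $\Omega>0$ is determined up to a constant factor by
\begin{equation}\label{Omega}
(\log\Omega)_x=\frac1{2\rho}-\frac{\rho|\E_x|^2}{2(\re\E)^2},\qquad
(\log\Omega)_y=\frac1{2\rho}-\frac{\rho|\E_y|^2}{2(\re\E)^2}.
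\end{equation}
The future is the direction of increasing $x$ and $y$. The point $(\theta,1-\theta)$ of the diagonal is labeled by $\theta\in(0,1)$. Its past cone is
\[
C_\theta=\{(x,y)\in\Int D: x\le\theta\le1-y\}.
\]

\subsection{The spectral parameter}
For $k$ outside the \emph{cut} $[x,1-y]$, let
\[
\lambda=\sqrt{\frac{k-(1-y)}{k-x}},\quad \re\lambda>0,\qquad z=\frac{1+\lambda}{1-\lambda}.
\]
Then $k=s+r(z+z^{-1})$. The complement of the cut in $\hat\C$ corresponds to $|z|>1$, and the two sides of the cut to the unit circle, on which $\lambda$ is imaginary. At fixed $k$,
\begin{equation}\label{zx}
z_x=z\lambda/\rho,\qquad z_y=z/(\lambda\rho).
\end{equation}
When a point $\theta$ is given, we put $\kappa=k-\theta$. Powers have their principal branch, except that powers of $z/\kappa$ are continued analytically from their positive value at infinity.

A function $F$ is called \emph{real} if $F(\bar k)=\overline{F(k)}$. Its boundary values on $\R$ from above and below are $F_+$ and $F_-$. We let
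\[
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad L(p)=\begin{pmatrix}1&0\\p&1\end{pmatrix},\qquad \mathbb S=\{J\in SU(2):J^T=J\}.
\]
The set $\mathbb S$ is a two-sphere with antipodal map $J\mapsto-J$. For a real diagonal matrix $B$, we write $\Psi\simeq\kappa^B$ if, for some $\epsilon>0$, the singular values of $\Psi(k)|\kappa|^{-B}$ are $1+O(|\kappa|^\epsilon)$ as $\kappa\to0$ off the real axis.

\subsection{Factorization of loops}
A loop is a smooth map from a circle around the origin to $GL(2,\C)$. We use the following classical facts, see \cite[Chapter 8]{PS} and \cite{GK}. All factors are smooth up to the circle.

\begin{enumerate}[(F1)]
\item Every loop can be written as $A=A^{\rm out}\kappa^NA^{\rm in}$. Here $N=\diag(n_1,n_2)$ has integer entries, $A^{\rm in}$ is analytic and invertible inside the circle, and $A^{\rm out}$ is analytic and invertible outside, including at $\infty$. Equivalently, every holomorphic vector bundle of rank two on $\hat\C$ is a sum of line bundles. If $|n_1-n_2|\le1$, then the pair $\{n_1,n_2\}$ is stable under small perturbations. If $A$ is close to $I$, then $N=0$, and the factors normalized by $A^{\rm in}(0)=I$ are unique and depend smoothly on $A$.

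\item Every positive definite loop on the unit circle equals $X^*X$, where $X$ is analytic and invertible for $1<|z|\le\infty$. The factor is unique up to a constant unitary matrix on the left. If $X(\infty)$ is taken positive definite, then $X$ depends smoothly on the loop.
\end{enumerate}

Real loops and bundles have real factors. For the normalized factors this follows from uniqueness. In (F1) it holds in general, because the columns of $(A^{\rm in})^{-1}$ are selected from finite-dimensional spaces of sections which are invariant under conjugation.

\begin{enumerate}[(F1)]\setcounter{enumi}{2}
\item Let $J$ be a smooth $\mathbb S$-valued function on an interval. Near each point of the interval, the relation $\Psi_-=J\Psi_+$ has a real invertible solution which is analytic off $\R$ and smooth up to $\R$ from both sides. Every solution with continuous boundary values is this one multiplied on the right by an analytic function.
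\end{enumerate}

To obtain (F3), extend $J$ to a loop on $\R\cup\{\infty\}$, apply (F1), and replace $\Psi$ by $c\Psi(k)+\overline{c\Psi(\bar k)}$ with a suitable constant $c$. The last assertion is Morera's theorem.

\section{Main results}\label{mainsec}

Write $\Lambda_x\Lambda^{-1}=Q_1+P_1$ and $\Lambda_y\Lambda^{-1}=Q_2+P_2$, with $Q_j$ antisymmetric and $P_j$ symmetric. Equation \eqref{ernst} is the compatibility condition of the Lax pair
\begin{equation}\label{lax}
\Phi_x=(Q_1+\lambda P_1)\Phi,\qquad \Phi_y=(Q_2+\lambda^{-1}P_2)\Phi .
\end{equation}
Let $\Phi_0(x,k)$ solve the first equation on $y=0$, and let $\Phi_1(y,k)$ solve the second on $x=0$, both with initial value $I$. These functions involve only the given waves. For $0<k<1$, define
\begin{equation}\label{TJ}
T_0(k)=\Phi_0(k,k+i0),\qquad T_1(k)=\Phi_1(1-k,k+i0),\qquad J_j=T_j^TT_j .
\end{equation}
The $T_j$ lie in $SU(2)$, and $J_0,J_1$ are smooth curves in $\mathbb S$ (Lemma \ref{Philemma}). We call them the \emph{curves} of the two waves.

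\begin{definition}\label{framedef}
Let $\theta\in(0,1)$, and let $U\subset\hat\C\setminus\{\theta\}$ be open and symmetric about $\R$. A \emph{frame} for $\theta$ on $U$ is a real, analytic, invertible $2\times2$-matrix function $\Psi$ on $U\setminus[0,1]$ with the following properties at the points of $U\cap[0,1]$:
\begin{enumerate}[$(a)$]
\item $\Psi$ has continuous invertible boundary values on $(0,1)$, and
\[
\Psi_-=J_0\Psi_+\ \text{ on }(0,\theta),\qquad \Psi_-=J_1\Psi_+\ \text{ on }(\theta,1);
\]
\item $\Phi_0(x,\cdot)\Psi$ extends analytically and invertibly to $k=0$, and $\Phi_1(y,\cdot)\Psi$ to $k=1$, for one and hence for all $x,y\in(0,1)$.
\end{enumerate}
\end{definition}

The relation $\Psi_-=J_j\Psi_+$ says that $T_j\Psi_+$ has real entries. If $\Psi$ and $\Psi'$ are frames on $U$, then $\Psi^{-1}\Psi'$ is analytic and invertible in all of $U$.

In the theorems, $\E_0$ and $\E_1$ are arbitrary waves.

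\begin{theorem}[Connection formula]\label{th1}
For every $\theta\in(0,1)$ there is exactly one number $v=v(\theta)\ge0$ for which the RH problem
\begin{equation}\label{RH}
\text{$\Psi$ is a frame for $\theta$ on $\hat\C\setminus\{\theta\}$},\qquad \Psi\simeq\kappa^{v\sigma_3/2},
\end{equation}
has a solution. It satisfies
\begin{equation}\label{cos}
\cos\pi v=\tfrac12\tr\big(J_0(\theta)J_1(\theta)^{-1}\big).
\end{equation}
If $\Psi$ is a solution and $M=\Psi(\infty)$, then $\det M=\pm1$, and there are $c,\epsilon>0$ such that
\begin{equation}\label{pointwise}
\dist\big(M^TgM,\,r^{v\sigma_3}\big)=O(\rho^\epsilon),\qquad \Omega=c\rho^{(v^2-1)/2}\big(1+O(\rho^\epsilon)\big)
\end{equation}
as $\rho\to0$ in $C_\theta$. If $v\ne1$, the Kretschmann scalar is comparable to $\rho^{-(v^2+3)}$ in this limit.
\end{theorem}

The next theorem uses the following family.

\begin{definition}\label{spikedef}
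Let $\theta,w\in\R$ and let $p$ be a real polynomial of degree at most $d$. Expand
\[
\varphi:=p(\kappa)\Big(\frac z\kappa\Big)^w=\sum_{j\le d}\varphi_j(x,y)z^j
\]
at $z=\infty$, and put $\varphi_j=0$ for $j>d$. The \emph{spike solution} with parameters $(\theta,w,p)$ is
\begin{equation}\label{spike}
\E_{\theta,w,p}=r^w\,\frac{\det(\delta_{ij}+i\varphi_{i+j})_{i,j=0}^d}{\det(\delta_{ij}+i\varphi_{i+j})_{i,j=1}^d},
\end{equation}
where the factor $i$ in front of $\varphi_{i+j}$ is the imaginary unit. The corresponding matrix \eqref{gdef} is denoted by $g_{\theta,w,p}$.
\end{definition}

These functions solve \eqref{ernst} in the half-plane $\rho>0$ (Lemma \ref{exactlemma}). The degrees $0$, $1$, and $2$ give the solutions of Kasner, Taub, and Lim (Section \ref{examplesec}).

\begin{theorem}[Uniform asymptotics]\label{th2}
Let $\theta_0\in(0,1)$ and let $d$ be the integer part of $v(\theta_0)$. There are an open interval $\Theta\ni\theta_0$ and constants $C,\epsilon,\rho_0>0$ such that the following hold.
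\begin{enumerate}[$(a)$]
\item For each $\theta\in\Theta$ there are $w\in\R$, a real polynomial $p$ of degree at most $d$, and a real matrix $M$ with $\det M=\pm1$, such that
\begin{equation}\label{uniform}
\dist\big(M^Tg(x,y)M,\ g_{\theta,w,p}(x,y)\big)\le C\rho^\epsilon,\qquad (x,y)\in C_\theta,\quad\rho\le\rho_0 .
\end{equation}
They are obtained from a frame $\Psi$ for $\theta$ on $\C\setminus\{\theta\}$ which satisfies
\begin{equation}\label{RH2}
\Psi\simeq\kappa^{w\sigma_3/2},\qquad \lim_{k\to\infty}\Psi L(p(\kappa))=M .
\end{equation}
\item If $v(\theta_0)$ is not an integer, then $w$, $p$, $M$ can be taken to depend smoothly on $\theta$, with $w=v(\theta_0)$ and $p=0$ at $\theta_0$.
\item If $\E_0$ is real-analytic near $\theta_0$ and $\E_1$ is real-analytic near $1-\theta_0$, then $v$ is continuous on $\Theta\setminus\{\theta_0\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The constants in \eqref{uniform} do not depend on $\theta$, and every point $(x,y)$ lies in the cone $C_s$. Thus \eqref{uniform} describes the solution in a full neighborhood of any compact part of the diagonal. Nothing is assumed about the set of spikes.
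\end{remark}

The value $J_0(k)$ depends only on the restriction of $\E_0$ to $[0,k]$. The third theorem shows that this dependence can be inverted.

\begin{theorem}[Inverse problem]\label{th3}
Let $x_0\in(0,1)$, and let $\hat J:(0,1)\to\mathbb S$ be any smooth curve which agrees with $J_0$ on $(0,x_0]$. Then there is exactly one wave which agrees with $\E_0$ on $[0,x_0]$ and has the curve $\hat J$. The same holds for $\E_1$, with $[1-x_0,1)$ in place of $(0,x_0]$.
\end{theorem}

We call $\mathcal M$ \emph{$C^2$-extendible across the diagonal} if it embeds isometrically in a Lorentzian four-manifold with a $C^2$ metric, in such a way that some timelike geodesic of $\mathcal M$ along which $\rho\to0$ can be continued past that limit.

\begin{theorem}[Horizons]\label{th4}\leavevmode
\begin{enumerate}[$(a)$]
\item The following are equivalent:
\begin{enumerate}[$(i)$]
\item $\mathcal M$ is $C^2$-extendible across the diagonal;
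\item $v=1$ on an open interval;
\item $J_1=-J_0$ on an open interval $\Theta$, and $v=1$ at one point of $\Theta$.
\end{enumerate}
If $(iii)$ holds, then $v=1$ on $\Theta$, and $\mathcal M$ extends smoothly across a Killing--Cauchy horizon over $\Theta$.
\item Let $[\theta_1,\theta_2]\subset(0,1)$ and $0<y_0<1-\theta_2$. Then the second wave can be changed for $y>y_0$, the first wave being kept fixed, so that $(iii)$ holds on an interval containing $[\theta_1,\theta_2]$.
\end{enumerate}
\end{theorem}

\begin{remark}
The extensions are not required to satisfy any field equations. In $(b)$ the front of the second wave is not touched, so the junction conditions of \cite{G,LM} are preserved.
\end{remark}

\begin{remark}
A characteristic triangle with its base on the singularity of a smooth $T^3$-Gowdy spacetime can be rescaled to $D$, and then carries data with $\alpha=0$. Hence Theorems \ref{th1}, \ref{th2}, and \ref{th4}$(a)$ apply to the universal cover of every such spacetime. In particular, the velocity of a real-analytic Gowdy solution has only finitely many discontinuities.
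\end{remark}

\section{Lax pair and eigenfunctions}\label{laxsec}

\subsection{The eigenfunction}
We first record that a solution is available for all data.

\begin{lemma}\label{existlemma}
For any two waves, the problem \eqref{ernst}--\eqref{data} has a unique solution, and it is smooth in $\Int D$.
\end{lemma}
\begin{proof}
By \cite[Theorems 2 and 3$(a)$]{LM}, it is enough to solve the RH problem of \cite[Theorem 1]{LM} at each point of $D$. We use the standard vanishing argument \cite{Z}. The contour consists of two loops around $z=-1$ and $z=1$, each invariant under $z\mapsto1/\bar z$. The equations which define the jump matrix $\mathsf v$ give $\mathsf v(z)\mathsf v(1/\bar z)^*=cI$ and $\det\mathsf v=c$, where $c=\re\E_0(x)$ on the first loop and $c=\re\E_1(y)$ on the second. Hence the problem has index zero. Let $m$ satisfy the jump condition and vanish at $\infty$. Then $m(z)m(1/\bar z)^*$, multiplied by positive constants inside the loops, is entire and vanishes at $\infty$. So $m=0$ on the unit circle, and therefore everywhere.
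\end{proof}

After division by $\sqrt{\re\E}$ and conjugation by a constant unitary matrix, the eigenfunction of \cite[Lemma 6.1]{LM} solves \eqref{lax}. We denote the result by $\Phi(x,y,k)$. It is real and analytic for $k\in\hat\C\setminus[0,1]$, with $\det\Phi=1$ and $\Phi(x,y,\infty)=\Lambda(x,y)$. It can be computed by integrating from $(0,0)$ through either $(x,0)$ or $(0,y)$.

\begin{lemma}\label{Philemma}\leavevmode
\begin{enumerate}[$(a)$]
\item $T_0$ and $T_1$ are smooth maps $(0,1)\to SU(2)$. Moreover, $T_0$ is analytic at $k$ if $\E_0$ is analytic at $k$, and $T_1$ is analytic at $k$ if $\E_1$ is analytic at $1-k$.
\item Let $(x,y)\in\Int D$. Then $\Phi(x,y,\cdot)$ has continuous boundary values on $(0,1)$, which are unitary on the cut. For each $\theta$ in the cut, $\Phi^{-1}$ is a frame on $\hat\C\setminus[x,1-y]$.
\item For $0<x<1$, $\Phi_0(x,\cdot)$ has continuous boundary values on $(0,1]$, which are unitary on $[x,1]$, and $\Phi_0^{-1}$ has the jump $J_0$ on $(0,x)$.
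\end{enumerate}
\end{lemma}
\begin{proof}
Consider the equation for $\Phi_0$, with integration variable $x'\in(0,x)$. Since $|\lambda|\le C|x'-\re k|^{-1/2}$, its coefficient is a continuous $L^1$-valued function of $k$ up to the interval $(0,1]$. For $k$ in this interval, the coefficient is skew-Hermitian when $x'<k$ and has real entries when $x'>k$. Hence $\Phi_{0+}$ is unitary for $k\ge x$, and it is a real matrix times $T_0(k)$ for $k\le x$. This proves $(c)$.

To study $T_0$ near a given point, split the integration at a fixed $x_1$ slightly to the left of it. The first piece is analytic in $k$. On the second, the substitution $x'=k-(k-x_1)u^2$ removes the singularity of $\lambda$. This proves $(a)$ for $T_0$, and $T_1$ is treated in the same way.

The matrix $\Phi(x,y,k)\Phi_0(x,k)^{-1}$ is obtained by integrating the $y$-equation. It is analytic near $(-\infty,x)$ and has real entries there. It is continuous up to $(0,1-y)$, and unitary on $[x,1-y)$. This gives $(b)$ on $[0,1-y)$. The path through $(0,y)$ gives it on $(x,1]$.
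\end{proof}

\subsection{Scale-invariant bounds}
Let $\nabla_x=\partial_x-[Q_1,\cdot\,]$ and $\nabla_y=\partial_y-[Q_2,\cdot\,]$.

\begin{lemma}\label{boundlemma}
Let $[\theta_1,\theta_2]\subset(0,1)$ and let $\rho_0$ be small. For all $m\ge0$, the functions $\rho^{m+1}\nabla^mP_j$ are bounded on $\{x\le\theta_2,\ 1-y\ge\theta_1,\ 0<\rho\le\rho_0\}$.
\end{lemma}
\begin{proof}
Equation \eqref{ernst} reads $\nabla_yP_1=\nabla_xP_2=(P_1+P_2)/(2\rho)$. With $u_j=\rho P_j$ this becomes
\[
\rho\nabla_yu_1=\tfrac12(u_2-u_1),\qquad \rho\nabla_xu_2=\tfrac12(u_1-u_2).
\]
Past-directed characteristics stay in the region until they reach the compact segment $\rho=\rho_0$. Hence $\max(|u_1|,|u_2|)$ is bounded by its maximum on that segment.

We continue by induction. The commutator of $\nabla_x$ and $\nabla_y$ is quadratic in $P_1$ and $P_2$, so the equation expresses mixed derivatives through derivatives of lower order. For $u=\rho^{m+1}\nabla_x^mP_1$ we thus get $\rho\nabla_yu=-(m+\frac12)u+O(1)$, and $u$ is bounded. The same applies to $\rho^{m+1}\nabla_y^mP_2$.
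\end{proof}

\subsection{Dressing}
The following lemma produces solutions of the Lax pair.

\begin{lemma}\label{dresslemma}
Let $B$ be a constant real diagonal matrix. Let $X(x,y,z)$ be smooth and invertible for $1\le|z|<\infty$, and real and analytic in $z$ for $|z|>1$. Suppose that $Y=Xz^B$ has the following properties:
\begin{enumerate}[$(i)$]
\item on the unit circle, $Y^*Y$ depends only on $k$;
\item for some function $\Pi(k)$ independent of $(x,y)$, the product $Y\Pi$ is analytic at $k=\infty$, with a value $\Lambda(x,y)$ of the form \eqref{gdef}.
\end{enumerate}
Then $Y$ satisfies the Lax pair \eqref{lax} associated with $\Lambda$. If only $x$ varies, the first equation holds.
\end{lemma}
\begin{proof}
Let $G=Y_xY^{-1}$, the derivative being taken at fixed $k$. Then $G$ is single-valued and analytic for $|z|>1$, and by $(ii)$ also at $\infty$, where it equals $\Lambda_x\Lambda^{-1}$. By \eqref{zx}, $(z+1)G$ is continuous up to the unit circle. By $(i)$, $G$ is skew-Hermitian there. Applying the reflection principle to $z^{-1}(z+1)^2G$, we see that $G$ is rational, with at most a simple pole at $z=-1$. Thus $G=Q+\lambda P$, with $Q$ skew-Hermitian and $P$ Hermitian. Both are real, and $Q+P=\Lambda_x\Lambda^{-1}$. The $y$-equation is obtained in the same way.
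\end{proof}

\section{The spike solutions}\label{spikesec}

Let $\mathcal H$ be the space of Laurent series $F=\sum_jF_jz^j$ with $F_j\in\R^2$, only finitely many positive powers, and $\|F\|^2:=\sum|F_j|^2<\infty$.

\begin{lemma}[Extremal problem]\label{minlemma}
We have $\re\E_{\theta,w,p}>0$, and for $\xi\in\R^2$,
\begin{equation}\label{min}
\xi^Tg_{\theta,w,p}\,\xi=\min\big\{\|F\|^2:\ F\in\mathcal H,\ \ L(-p)(z/\kappa)^{w\sigma_3/2}F=\xi+O(z^{-1})\big\}.
\end{equation}
\end{lemma}
\begin{proof}
Since $z/\kappa\to1/r$, the constraint on $F=(f_1,f_2)^T$ is
\[
f_1=c_1+O(z^{-1}),\qquad f_2=\varphi f_1+c_2+O(z^{-1}),
\]
where $c_1=r^{w/2}\xi_1$ and $c_2=r^{-w/2}\xi_2$. Write $f_1=\sum_{j\ge0}u_jz^{-j}$. The coefficients $u_j$ with $j>d$, and the negative powers in $f_2$, are unconstrained and vanish at the minimum. With $H=(\varphi_{i+j})_{i,j=0}^d$ and $e=(1,0,\dots,0)^T$, we must therefore minimize $|u|^2+|Hu+c_2e|^2$ subject to $u_0=c_1$.

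Let $a=e^T(I+H^2)^{-1}e>0$ and $b=e^TH(I+H^2)^{-1}e$. Without the constraint, the minimum is $ac_2^2$ and is attained with $u_0=-bc_2$. Hence the constrained minimum is $ac_2^2+(c_1+bc_2)^2/a$. By \eqref{gdef}, this equals $\xi^Tg\xi$ for the potential with
\[
1/\E=r^{-w}(a-ib)=r^{-w}e^T(I+iH)^{-1}e .
\]
Cramer's rule turns this into \eqref{spike}.
\end{proof}

\begin{lemma}\label{Xlemma}
Let $X(z)$ be real, analytic, and invertible for $1<|z|<\infty$, with singular values in $[e^{-\eta}-o(1),e^\eta+o(1)]$ as $|z|\to1$. Suppose that $X(z/\kappa)^{-w\sigma_3/2}L(p)$ is analytic at $\infty$ with an invertible value $A$. Then
\[
e^{-2\eta}g_{\theta,w,p}\le A^TA\le e^{2\eta}g_{\theta,w,p}.
\]
\end{lemma}
\begin{proof}
Multiplication by $X$ is a bijection of $\mathcal H$. By Parseval's identity on circles $|z|=R\downarrow1$, it changes norms by a factor between $e^{-\eta}$ and $e^\eta$. It transforms the constraint in \eqref{min} into $XF=A\xi+O(z^{-1})$. Under this constraint, the minimum of $\|XF\|^2$ is $|A\xi|^2$.
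\end{proof}

\begin{lemma}\label{exactlemma}
The function $\E_{\theta,w,p}$ solves \eqref{ernst} for $\rho>0$.
\end{lemma}
\begin{proof}
Let $\psi=\sum_{j\ge0}\varphi_jz^j$. Factor $L(\psi)^*L(\psi)=X_0^*X_0$ by (F2). Then $X=X_0L(-\psi)$ is unitary on the unit circle, and
\[
X(z/\kappa)^{-w\sigma_3/2}L(p)=X_0L(\varphi-\psi)(z/\kappa)^{-w\sigma_3/2}
\]
is analytic and invertible at $\infty$. By Lemma \ref{Xlemma} with $\eta=0$, its value $A$ there satisfies $A^TA=g_{\theta,w,p}$. After multiplying $X$ on the left by an orthogonal matrix, we have $A=\Lambda$. Lemma \ref{dresslemma} now applies with $B=-w\sigma_3/2$ and $\Pi=\kappa^{w\sigma_3/2}L(p)$, and \eqref{ernst} follows from the compatibility of \eqref{lax}.
\end{proof}

The next lemma is the key step. It converts information about a frame near $\theta$ into an estimate for the solution. Its constants do not depend on $w$, $p$, or $M$.

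\begin{lemma}[Comparison]\label{complemma}
Let $(x,y)\in C_\theta$, and let $\Psi$ be a frame for $\theta$ on $\C\setminus\{\theta\}$. Suppose that $\Psi L(p(\kappa))$ tends to an invertible matrix $M$ as $k\to\infty$. Suppose also that the singular values of $\Psi|\kappa|^{-w\sigma_3/2}$ lie in $[e^{-\eta},e^\eta]$ for all nonreal $k$ with $|\kappa|\le2\rho$. Then
\[
e^{-2\eta}g_{\theta,w,p}\le M^Tg(x,y)M\le e^{2\eta}g_{\theta,w,p}.
\]
\end{lemma}
\begin{proof}
Since $\theta$ lies in the cut, $z/\kappa$ is analytic and nonzero for $1<|z|\le\infty$. Put
\[
X=\Phi(x,y,k)\,\Psi(k)\,(z/\kappa)^{w\sigma_3/2}.
\]
Both $\Phi^{-1}$ and $\Psi$ are frames outside the cut, so $X$ is real, analytic, and invertible for $1<|z|<\infty$. On the cut, $|\kappa|\le\rho$, and $\Phi$ is continuous and unitary. Hence the singular values of $X$ behave as required in Lemma \ref{Xlemma}. That lemma applies with $A=\Lambda M$.
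\end{proof}

\section{Proofs of main results}\label{proofsec}

\subsection{Local frames}
Let $S=T_0T_1^{-1}$. The matrix $S^TS$ is symmetric and unitary, and it is conjugate to $J_1^{-1}J_0$. Fix $\theta_0$. For $\theta$ near $\theta_0$, a branch of the logarithm gives a smooth real symmetric matrix $B(\theta)$ with
\begin{equation}\label{Bdef}
e^{-2\pi iB}=S^TS .
\end{equation}
We choose the branch so that the eigenvalues of $B(\theta_0)$ differ by at most $1/2$. Then those of $B(\theta)$ differ by at most $2/3$ for nearby $\theta$, and $\tr B$ is a constant integer. By \eqref{Bdef}, the unitary matrix $Se^{i\pi B}$ is orthogonal, so it has real entries.

Since the jumps are not analytic, we construct local frames by solving a $\bar\partial$-equation, in the spirit of \cite{MM}.

\begin{lemma}\label{loclemma}
There are $\delta,C>0$ such that, for all $\theta$ near $\theta_0$, there is a frame for $\theta$ on $0<|\kappa|<\delta$ of the form
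\begin{equation}\label{loc}
\Psi_\loc=R\,(I+Z)\,\kappa^{B(\theta)},\qquad R\ \text{unitary},\qquad |Z|\le C|\kappa|^{1/3}.
\end{equation}
As functions of $\kappa$, both $R$ and $Z$ depend smoothly on $\theta$ in $L^\infty$.
\end{lemma}
\begin{proof}
For $\im\kappa>0$, let
\[
R=\begin{cases}T_1(\theta+\re\kappa)^{-1},&\re\kappa\ge0,\\ T_0(\theta+\re\kappa)^{-1}S(\theta),&\re\kappa\le0,\end{cases}
\]
and put $R(\bar\kappa)=\overline{R(\kappa)}$. Then $R$ is unitary and Lipschitz in each half-disk, so $\mu=R^{-1}\bar\partial R$ is bounded there. The function $R\kappa^B$ satisfies the jump conditions. Indeed, $T_1(R\kappa^B)_+=\kappa^B$ for $\kappa>0$, and $T_0(R\kappa^B)_+=Se^{i\pi B}|\kappa|^B$ for $\kappa<0$, and both have real entries.

Consider the equation
\begin{equation}\label{Zeq}
Z(\kappa)=-\frac1\pi\iint_{|\zeta|<\delta}\kappa^B\zeta^{-B}\mu(\zeta)\big(I+Z(\zeta)\big)\zeta^B\kappa^{-B}\,\frac{\kappa\,dA(\zeta)}{\zeta(\kappa-\zeta)} .
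\end{equation}
We have $|\kappa^B\zeta^{-B}|\,|\zeta^B\kappa^{-B}|\le\max(|\kappa/\zeta|,|\zeta/\kappa|)^{2/3}$. Rescaling $\zeta$ by $|\kappa|$ shows that
\[
\iint_{|\zeta|<\delta}\max\Big(\Big|\frac\kappa\zeta\Big|,\Big|\frac\zeta\kappa\Big|\Big)^{2/3}\frac{|\kappa|\,dA(\zeta)}{|\zeta||\kappa-\zeta|}\le C|\kappa|^{1/3}\delta^{2/3},\qquad|\kappa|<\delta .
\]
For small $\delta$, equation \eqref{Zeq} is therefore a contraction in $L^\infty$. Its solution is real by uniqueness, and satisfies $|Z|\le\min(\frac12,C|\kappa|^{1/3})$. Derivatives of the kernel with respect to $\theta$ only introduce powers of $1+|\log|\kappa/\zeta||$, which leave the integral bounded. Hence $Z$ depends smoothly on $\theta$.

By \eqref{Zeq}, $X=\kappa^{-B}(I+Z)\kappa^B$ is a constant plus the solid Cauchy transform of $-\kappa^{-B}\mu\kappa^BX=O(|\kappa|^{-2/3})$. So $X$ is continuous in the disk and $\bar\partial X=-\kappa^{-B}\mu\kappa^BX$. It follows that $\Psi_\loc=R\kappa^BX$ is analytic off the real axis and has the same jumps as $R\kappa^B$.
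\end{proof}

Multiplying $\Psi_\loc$ on the right by an orthogonal matrix preserves the form \eqref{loc} and conjugates $B$. In this way we may assume that $B(\theta_0)=\diag(b_1,b_2)$. If $b_1\ne b_2$, we may assume that $B(\theta)$ is diagonal for all $\theta$ near $\theta_0$, without losing smoothness.

\subsection{Proof of Theorem \ref{th1}}
We take $\theta=\theta_0$ in the above.

\subsubsection{Solution of the RH problem}
Choose $(x,y)$ with $x<\theta<1-y$ and $\rho<\delta/4$. Then $\Phi\Psi_\loc$ is analytic and invertible for $\delta/4<|\kappa|<\delta$. By (F1),
\[
\Phi\Psi_\loc G_0=A^{\rm out}\kappa^N,
\]
where $G_0(\kappa)$ is real, analytic, and invertible for $|\kappa|<\delta$. The function
\begin{equation}\label{Psi0}
\Psi=\Psi_\loc G_0\kappa^{-N}=\Phi^{-1}A^{\rm out}
\end{equation}
is a frame on $\hat\C\setminus\{\theta\}$.

We are free to interchange the columns of $G_0$ together with $n_1$ and $n_2$, to rescale them, and to add a multiple of the column with the smaller $n_j$ to the other one. If $b_1=b_2$, we use these operations to make $G_0(0)$ orthogonal. If $b_1>b_2$, we use them to make the $(21)$-entry of $G_0(0)$ zero and its diagonal entries one. Then
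\begin{equation}\label{G0}
\kappa^BG_0\kappa^{-B}=I+O(|\kappa|^\epsilon),\qquad\epsilon=\min(|b_1-b_2|,\tfrac13).
\end{equation}
The case $b_1<b_2$ is symmetric. In all cases $\Psi\simeq\kappa^{B-N}$.

The function $\det\Psi$ is analytic and nonzero on $\hat\C\setminus\{\theta\}$, and its modulus behaves like a power of $|\kappa|$. Hence it is constant, and $\tr(B-N)=0$. Interchanging the indices $1$ and $2$ if necessary, we obtain
\begin{equation}\label{BN}
B-N=v\sigma_3/2,\qquad v\ge0 .
\end{equation}
This solves \eqref{RH}, and \eqref{cos} follows from \eqref{Bdef}.

\subsubsection{Asymptotics}
Let $(v,\Psi)$ be any solution of \eqref{RH}. Lemma \ref{complemma} with $w=v$, $p=0$, and $\eta=O(\rho^\epsilon)$ gives $|\det M|=1$ and the first estimate in \eqref{pointwise}. In particular, $\tr g$ is comparable to $\rho^{-v}$, so $v$ is unique.

For small $\tau>0$, put $x=\theta-\tau x'$ and $y=1-\theta-\tau y'$, where $x',y'\ge0$ and $1\le x'+y'\le2$. On this fixed set, the maps
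\[
g_\tau=\tau^{-v\sigma_3/2}M^TgM\tau^{-v\sigma_3/2}
\]
converge to $((x'+y')/4)^{v\sigma_3}$ at the rate $\tau^\epsilon$. Every derivative of $g$ has the form $\Lambda^T(\cdots)\Lambda$, with a polynomial in the $\nabla^mP_j$ in the middle. So Lemma \ref{boundlemma} shows that $g_\tau$ is bounded in every $C^m$. By interpolation, the convergence holds in every $C^m$, with a smaller $\epsilon\in(0,1)$. In the coordinates $(r,s)$, equations \eqref{Omega} now give
\begin{equation}\label{ders}
|g^{-1/2}g_sg^{-1/2}|+|(\log\Omega)_s|+\Big|(\log\Omega)_r-\frac{v^2-1}{2r}\Big|=O(\rho^{\epsilon-1})\quad\text{in }C_\theta .
\end{equation}
Integration yields the second estimate in \eqref{pointwise}.

Divide the metric \eqref{metric} by $\tau^{(v^2+3)/2}$. After a linear change of the $\xi^a$, the result converges in $C^2$ to a Kasner metric with exponents $(v^2-1,\,2+2v,\,2-2v)/(v^2+3)$. The Kretschmann scalar of that metric is positive unless $v=1$. This proves the last statement of the theorem. \qed

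\subsection{Proof of Theorem \ref{th2}}
Let $v_0=v(\theta_0)$. Let $\Psi^0$, $G_0$, and $N$ be the objects in \eqref{Psi0} at the point $\theta_0$. By \eqref{BN}, $v_0$ is an integer exactly when $B(\theta_0)$ is scalar.

\subsubsection{A family of frames}
For $\theta$ near $\theta_0$ and $\delta/4<|\kappa|<\delta$, the jump conditions for $\theta$ and for $\theta_0$ agree. Hence
\[
A_\theta(\kappa)=\Psi^0(\theta+\kappa)^{-1}\,\Psi_\loc\,G_0(\kappa)\,\kappa^{-N}
\]
is analytic in this annulus, where $\Psi_\loc$ is the local frame for $\theta$. By Lemma \ref{loclemma} and (F3), it defines a smooth family of real loops on $|\kappa|=\delta/2$, with $A_{\theta_0}=I$. By (F1), $A_\theta=A^{\rm out}A^{\rm in}$ with $A^{\rm in}(0)=I$, and the factors are smooth in $\theta$.

Let $p$ be the Taylor polynomial of degree $d$ of $-A^{\rm in}_{21}/A^{\rm in}_{11}$ at $\kappa=0$, and let $G=L(p)A^{\rm in}$. Then
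\begin{equation}\label{G}
A_\theta=A^{\rm out}L(-p)G,\qquad G(0)=I,\qquad G_{21}=O(\kappa^{d+1}).
\end{equation}
Define
\begin{equation}\label{Psi}
\Psi=\begin{cases}\Psi_\loc G_0\kappa^{-N}G^{-1},&|\kappa|\le\delta/2,\\ \Psi^0A^{\rm out}L(-p),&|\kappa|\ge\delta/2 .\end{cases}
\end{equation}
By \eqref{G}, this is a frame for $\theta$ on $\C\setminus\{\theta\}$, and $\Psi L(p)$ tends to $M=\Psi^0(\infty)A^{\rm out}(\infty)$ at infinity. All error terms below are uniform for $\theta$ in a small interval $\Theta$.

\subsubsection{Noninteger velocity}
Suppose that $v_0$ is not an integer. Then $B(\theta)$ is diagonal, and $B(\theta)-N=w\sigma_3/2$, where $w$ is smooth and $w(\theta_0)=v_0$. For $\Theta$ small, $w$ stays in a compact subset of $(d,d+1)$. By \eqref{loc},
\[
\Psi=R(I+Z)\,\big(\kappa^BG_0\kappa^{-B}\big)\,\big(\kappa^{w\sigma_3/2}G^{-1}\kappa^{-w\sigma_3/2}\big)\,\kappa^{w\sigma_3/2}.
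\]
The matrix $\kappa^BG_0\kappa^{-B}$ is $I+O(|\kappa|^\epsilon)$, as in \eqref{G0}. The next factor is $I+O(|\kappa|)+O(|\kappa|^{d+1-w})$ by \eqref{G}. Thus $\Psi\simeq\kappa^{w\sigma_3/2}$ uniformly in $\theta$. Lemma \ref{complemma} gives \eqref{uniform} and $|\det M|=1$. This proves $(a)$ in the present case, and also $(b)$.

\subsubsection{Integer velocity}
Now suppose that $v_0=d$. Then $n_2-n_1=d$ by \eqref{BN}, and $G_0(0)$ is orthogonal. By \eqref{G}, $\kappa^{-N}G^{-1}\kappa^N=I+O(\kappa)$. For each $\theta$, choose an orthogonal matrix $K$ such that $K'=G_0(0)K$ diagonalizes $B(\theta)$, say $B(\theta)K'=K'B'$. Then
\[
\Psi\kappa^NK=R(I+Z)\kappa^B\big(I+O(\kappa)\big)K'=R\big(I+O(|\kappa|^{1/3})\big)K'\kappa^{B'} .
\]

At infinity, the entries of $\Psi\kappa^NK$ are $O(\kappa^{n_2})$, because $\deg p\le n_2-n_1$. Its determinant has exact order $\kappa^{n_1+n_2}$. Perform real row operations which are analytic and invertible at infinity, using as pivot the entry of highest order in the second column. They give
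\[
\Psi\kappa^NK=A'L(-p')\kappa^{N'},
\]
where $A'$ is analytic and invertible at $\infty$, $p'$ is a real polynomial, $N'=\diag(n_1',n_2')$, and $\tr N'=\tr N$. The entries of $L(-p')\kappa^{N'}$ are still $O(\kappa^{n_2})$. Hence $n_2'\le n_2$, so $n_1'\ge n_1$, and $\deg p'\le n_2-n_1'\le d$.

The matrix $B'-N'$ is diagonal and trace-free, so it equals $w\sigma_3/2$ for some real $w$. The frame $\Psi\kappa^NK\kappa^{-N'}$ satisfies \eqref{RH2} with $p'$ and $M=A'(\infty)$, and its error term at $\theta$ is uniformly $O(|\kappa|^{1/3})$. Lemma \ref{complemma} completes the proof of $(a)$.

\subsubsection{Analytic data}
Under the assumptions of $(c)$, the functions $T_0$, $T_1$, and $B$ are analytic near $\theta_0$. By Rellich's theorem \cite{K}, $B(k)=K(k)\diag(b_1(k),b_2(k))K(k)^{-1}$, where $K$, $b_1$, $b_2$ are analytic and $K$ is orthogonal for real $k$. For $\im k>0$ put
\[
\Psi_\theta=T_1(k)^{-1}K(k)\diag\big(\kappa^{b_1(k)},\kappa^{b_2(k)}\big),
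\]
and extend by reality. As in Lemma \ref{loclemma}, this is a local frame for $\theta$, and $\Psi_\theta\simeq\kappa^{\diag(b_1(\theta),b_2(\theta))}$.

Let $\Psi$ solve \eqref{RH} at $\theta$. Call a pair of integers $(m_1,m_2)$ \emph{admissible} at $\theta$ if, for some nonzero vector polynomial $q$ in $1/\kappa$,
\[
\Psi q=\Psi_\theta\diag(\kappa^{m_1},\kappa^{m_2})F\quad\text{with $F$ analytic at $\theta$.}
\]
We always have $|\Psi q|\ge c|\kappa|^{v/2}$ near $\theta$, while the first column of $\Psi$ is $O(|\kappa|^{v/2})$. Therefore
\begin{equation}\label{vmax}
v(\theta)/2=\max_{(m_1,m_2)\text{ admissible}}\ \min\big(b_1(\theta)+m_1,\ b_2(\theta)+m_2\big),
\end{equation}
and the maximum is attained for $m_j=\lceil v/2-b_j\rceil$. Since $v$ is locally bounded by Lemma \ref{boundlemma}, finitely many pairs suffice.

Fix a small circle around $\theta_0$, and fix $(x,y)$ so that the cut lies inside it and contains $\theta_0$ in its interior. A pair is admissible exactly when there is a nonzero $F$, analytic inside the circle, for which $\Phi\Psi_\theta\diag(\kappa^{m_1},\kappa^{m_2})F$ extends analytically to the outside, including $\infty$. Such $F$ form the kernel of a Toeplitz operator with an invertible smooth symbol. This Fredholm operator depends analytically on $\theta$, so the dimension of its kernel is constant in a punctured neighborhood of $\theta_0$. Now \eqref{vmax} proves $(c)$. \qed

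\subsection{Proof of Theorem \ref{th3}}
We treat the first wave, so $y=0$ and the cut is $[x,1]$. The second wave is handled by exchanging $x$ with $y$ and $k$ with $1-k$.

\subsubsection{Uniqueness}
Suppose that two waves agree on $[0,x_0]$ and have the same curve on $(0,x]$. By Lemma \ref{Philemma}$(c)$, the quotient $\hat\Phi_0\Phi_0^{-1}$ of their eigenfunctions at $x$ is analytic and invertible for $1<|z|\le\infty$, and has unitary boundary values. By the maximum principle, the quotient and its inverse are contractions, so it is a constant unitary matrix. Evaluation at $\infty$ shows that the two waves have the same value at $x$.

\subsubsection{Existence}
Fix $x_1\in(x_0,1)$, and alter $\hat J$ on $(x_1,1)$ so that it equals $I$ near $1$. Consider the real holomorphic bundle on $\hat\C$ with the following local frames: $\Phi_0(x_0,\cdot)^{-1}$ near $0$, the solutions of $\Psi_-=\hat J\Psi_+$ given by (F3) near points of $(0,1)$, and $I$ elsewhere. By (F1), it has a real frame $\Psi$ over $\C$ such that $\Psi k^{-N}$ is analytic and invertible at $\infty$ for some integer diagonal matrix $N$.

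Since $\hat J$ is unitary, $W=\Psi_+^*\Psi_+=\Psi_-^*\Psi_-$ is a smooth, real, positive definite function on $(0,\infty)$. For $0<x\le x_1$, use (F2) to write
\[
z^NW(k)z^{-N}=X^*X,\qquad|z|=1,
\]
and put $\hat\Phi=Xz^N\Psi^{-1}$. Then $\hat\Phi$ is unitary on the cut, and it is analytic and invertible at $\infty$. Its determinant is analytic and nonzero for $1<|z|\le\infty$ and has modulus one on the circle, so it is constant. After multiplying $X$ on the left by an orthogonal matrix, $\hat\Phi(\infty)$ has the form \eqref{gdef}. This defines a smooth function $\hat\E_0(x)$ with positive real part.

For $x\le x_0$, the uniqueness argument shows that $\hat\Phi=\Phi_0$ and $\hat\E_0=\E_0$. By Lemma \ref{dresslemma} with $B=N$ and $\Pi=\Psi^{-1}$, the function $\hat\Phi$ solves the $x$-equation associated with $\hat\E_0$. Hence it is the eigenfunction of $\hat\E_0$ for all $x\le x_1$. Its inverse has the jump $\hat J$ on $(0,x)$, so $\hat J$ is the curve of $\hat\E_0$ on $(0,x_1)$. By uniqueness, the waves obtained for different $x_1$ agree, and we let $x_1\to1$. \qed

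\subsection{Proof of Theorem \ref{th4}}
The implication $(ii)\Rightarrow(iii)$ follows from \eqref{cos}, because $-I$ is the only matrix in $SU(2)$ with trace $-2$.

\subsubsection{Antipodal curves}\label{antipodal}
Suppose that $J_1=-J_0$ on an open interval $\Theta$. Fix $\theta\in\Theta$ and let $\Psi$ solve \eqref{RH}. By \eqref{cos}, $v=v(\theta)$ is odd. Hence
\[
\Psi^\circ=\Psi\kappa^{-v\sigma_3/2}
\]
has the jump $J_1$ on both sides of $\theta$ in $\Theta$. It is bounded near $\theta$, and so is its inverse. By (F3) and the removable singularity theorem, it is smooth up to all of $\Theta$. Thus $W=(\Psi^\circ_\pm)^*\Psi^\circ_\pm$ is smooth and positive definite on $\Theta$.

For any $(x,y)$ whose cut lies in $\Theta$, the function $\Psi^\circ z^{v\sigma_3/2}$ is a frame outside the cut. So $X=\Phi\Psi^\circ z^{v\sigma_3/2}$ is analytic and invertible for $1<|z|\le\infty$, and
\[
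X^*X=z^{-v\sigma_3/2}\,W\big(s+r(z+z^{-1})\big)\,z^{v\sigma_3/2},\qquad|z|=1 .
\]
The right-hand side is a positive definite loop which depends smoothly on $(r,s)$, also for $r\le0$. The substitution $(r,z)\mapsto(-r,-z)$ conjugates it by $\sigma_3$. By (F2), $\Gamma=X(\infty)^*X(\infty)$ is therefore smooth and positive definite up to and across $r=0$, and
\begin{equation}\label{Gamma}
M^TgM=r^{v\sigma_3/2}\,\Gamma\,r^{v\sigma_3/2},\qquad\Gamma(-r,s)=\sigma_3\Gamma(r,s)\sigma_3 .
\end{equation}
In particular, the velocity is constant on $\Theta$.

\subsubsection{The horizon}
Assume $(iii)$, so that $v=1$ in \eqref{Gamma}. After a linear change of the $\xi^a$ we may take $M=I$. Put $t=2r$. Then \eqref{Gamma} says that
\[
\E=\tfrac t2e^a+it^2b,
\]
where $a$ and $b$ are smooth functions of $(t^2,s)$. Equations \eqref{Omega} take the form
\[
(\log\Omega)_t=-\frac1{2t}+\frac{t(|\E_t|^2+|\E_s|^2)}{2(\re\E)^2},\qquad(\log\Omega)_s=\frac{t\re(\E_t\bar\E_s)}{(\re\E)^2}.
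\]
Hence $(\log\Omega-a)_t$ is smooth and odd in $t$, and $(\log\Omega-a)_s$ vanishes at $t=0$. It follows that $2\Omega=c^2e^a(1+t^2h)$, with a constant $c>0$ and a smooth function $h(t^2,s)$. With $\xi^1=c\chi$, the metric \eqref{metric} is
\[
c^2e^a\big(-dt^2+t^2d\chi^2+ds^2\big)+c^2e^ah\,t^2(ds^2-dt^2)+4e^{-a}\big(d\xi^2+cb\,t^2d\chi\big)^2 .
\]
Let $U=te^\chi$ and $V=te^{-\chi}$. Then $-dt^2+t^2d\chi^2=-dU\,dV$, and $t^2$, $t\,dt$, $t^2d\chi$ are smooth in $(U,V)$. So the metric extends smoothly across the null hypersurface $\{U=0,\ V>0\}$, which is generated by the Killing field $\partial_\chi$. This proves $(iii)\Rightarrow(i)$ and the last statement of $(a)$.

\subsubsection{Necessity}
Assume $(i)$, and let $\gamma$ be a unit speed timelike geodesic which reaches the diagonal at $\theta$ and continues in the extension for a further proper time $\tau_0$. By \eqref{Omega}, $\rho^{1/2}\Omega$ is nonincreasing towards the future. Hence a timelike curve which starts near a late point of $\gamma$ has remaining length $O(\rho^{3/4})$ in $\mathcal M$.

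The momenta $\pi=(\pi_a)$ conjugate to the $\xi^a$ are conserved. Keep them fixed at their values on $\gamma$, and use $t=2r$ as parameter. Then $s$ and its conjugate momentum $\pi_s$ obey Hamilton's equations with the Hamiltonian
\[
\pm\sqrt{\pi_s^2+\nu},\qquad\nu=2\Omega\big(1+\rho^{-1}\pi^Tg^{-1}\pi\big).
\]
At a small time $t_0$, let $(s,\pi_s)$ vary in a small disk $\Delta$ around the values on $\gamma$. The corresponding geodesics reach the diagonal in proper time less than $\tau_0$. By continuous dependence on the initial data, they stay in a compact subset of the extension meanwhile. So the Kretschmann scalar is bounded along them, and by Theorem \ref{th1} each of them ends at a point $\theta'$ with $v(\theta')=1$. Since $x\le\theta'\le1-y$ along the geodesic, $\theta'$ is a continuous function on $\Delta$.

Suppose that $(ii)$ fails. Then $\theta'$ is constant, and all these geodesics lie in $C_\theta$, with $v(\theta)=1$. In this cone, \eqref{pointwise} and \eqref{ders} give $\nu=O(t^{-2})$ and $(\log\nu)_s=O(t^{\epsilon-1})$. Therefore
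\[
\Big|\frac{d\pi_s}{dt}\Big|\le\tfrac12\sqrt\nu\,|(\log\nu)_s|=O(t^{\epsilon-2}),
\]
so that $\pi_s=O(t^{\epsilon-1})$. Since $|s-\theta|\le t$, the image of $\Delta$ at time $t$ has area $O(t^\epsilon)$. But the Hamiltonian flow preserves area. This contradiction proves $(i)\Rightarrow(ii)$.

\subsubsection{Proof of $(b)$}
Choose a smooth curve in $\mathbb S$ which equals $J_1$ on $[1-y_0,1)$, equals $-J_0$ near $[\theta_1,\theta_2]$, and equals $I$ near some point $k_1\in(\theta_2,1-y_0)$. By Theorem \ref{th3} it belongs to a wave with the same front. By Section \ref{antipodal}, the velocity on $[\theta_1,\theta_2]$ is a constant $2m+1$. We will reduce it to $1$.

Fix $\theta\in[\theta_1,\theta_2]$. The frames for $\theta$, together with $\Psi^\circ\kappa^{1/2}$ as the frame near $\theta$, define a holomorphic bundle $\mathcal B$ on $\hat\C$. It does not depend on which smooth local solution $\Psi^\circ$ of the jump relation is used. Since $\Psi=\Psi^\circ\kappa^{1/2}\diag(\kappa^m,\kappa^{-m-1})$, we have $\mathcal B\cong\mathcal O(m)\oplus\mathcal O(-m-1)$. Thus the splitting type of $\mathcal B$ determines the velocity.

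Let $\psi$ be the first column of $\Psi$, and choose a rotation $K$ such that the first component of $K^{-1}\psi(k_1)$ is nonzero. Let $\chi$ be a smooth function which decreases from $1$ to $0$ on $[k_1-\delta,k_1+\delta]$, and put
\[
a(k)=\exp\Big(-\int\chi'(u)\log(k-u)\,du\Big).
\]
The function $a$ is analytic and nonzero in $\C$ outside this interval, and has smooth nonzero boundary values with argument $\pm\pi\chi$. Replace the curve on the interval by $Ke^{-2\pi im\chi\sigma_3}K^T\in\mathbb S$. The new curve is smooth, and $Ka^{m\sigma_3}$ is a frame for it near $k_1$.

As $\delta\to0$, $a$ converges to $k-k_1$ on a fixed circle around $k_1$. So the transition functions of the new bundle converge to those of the bundle $\mathcal B'$ with the frame $K(k-k_1)^{m\sigma_3}$ near $k_1$. As a section of $\mathcal B'$, $\psi$ has a zero of order $m$ at $\theta$, a pole of order $m$ at $k_1$, and no other zeros or poles. It therefore spans a subbundle $\mathcal O$, with quotient $\mathcal O(-1)$. Every such extension splits, so $\mathcal B'\cong\mathcal O\oplus\mathcal O(-1)$. This type is stable by (F1). For small $\delta$, the wave which Theorem \ref{th3} associates with the new curve thus has $v(\theta)=1$. \qed

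\section{Examples}\label{examplesec}

\subsection{The first spike solutions}
Put $u=s-\theta$. For $p=\kappa^j$ we have
\[
\varphi=r^{j-w}z^j\Big(1+\frac u{rz}+\frac1{z^2}\Big)^{j-w}.
\]
A constant $p$ gives the Kasner solution $r^w+ip$. For $p=c\kappa$, formula \eqref{spike} gives Taub's solution of Bianchi type II,
\[
\E=r^w+c^2r^{2-w}+ic(1-w)u,
\]
which bounces from the velocity $w$ to $2-w$. Near a point with $1<v(\theta_0)<2$, Theorem \ref{th2} provides smooth functions $w(\theta)$ and $c(\theta)$. The velocity is $w$ on the zero set of $c$ and $2-w$ elsewhere, and \eqref{uniform} holds whatever this zero set may be.

For $p=c\kappa^2$ we find
\[
\E=r^w\Big(1+i\varphi_0+\varphi_2^2+\frac{\varphi_1^2}{1+i\varphi_2}\Big),
\]
where
\[
\varphi_2=cr^{2-w},\qquad\varphi_1=c(2-w)ur^{1-w},\qquad\varphi_0=c(2-w)r^{-w}\big(r^2+\tfrac12(1-w)u^2\big).
\]
This is Lim's solution \cite{L}. For $w\ne2$, any other quadratic polynomial gives the same solution, up to a translation in $s$ and an additive imaginary constant. Hence the solutions of Kasner, Taub, and Lim describe every smooth solution near every point with $2<v(\theta_0)<3$.

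\subsection{The Khan--Penrose and Ferrari--Ib\'a\~nez solutions}
The Khan--Penrose potential is
\[
\E_{KP}=\frac{1+\eta}{1-\eta},\qquad\eta=\sqrt{x(1-y)}+\sqrt{y(1-x)} .
\]
Here $P_1=\sigma_3/(2\sqrt x(1-x))$ on $y=0$, which gives $T_0=e^{i\pi\sigma_3/2}=T_1^{-1}$ and $J_0=J_1=-I$. Near $k=0$, $\Phi_0$ is an analytic invertible function times $(-k)^{-\sigma_3/2}$, and $\Phi_1$ behaves in the same way near $k=1$. Hence
\[
\Psi=\Big(\frac{\sqrt{k(k-1)}}{\kappa\sqrt{\theta(1-\theta)}}\Big)^{\sigma_3}\begin{pmatrix}0&1\\1&0\end{pmatrix}
\]
solves \eqref{RH} with $v=2$. Theorem \ref{th1} yields $\E_{KP}\sim16\,\theta(1-\theta)\rho^{-2}$. This agrees with the identity $1-\eta^2=\rho^2\big(\sqrt{(1-x)(1-y)}+\sqrt{xy}\big)^{-2}$.

The potentials $\rho\E_{KP}$ and $\rho^{-1}\E_{KP}$, found by Ferrari and Ib\'a\~nez \cite{FI}, both have $J_1=-J_0$ on $(0,1)$. The first has $v=1$ and ends in a horizon. The second has $v=3$ and ends in a curvature singularity. Thus the condition on $v$ in Theorem \ref{th4}$(a)(iii)$ cannot be dropped.

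\end{document}
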